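\documentclass[10pt,letterpaper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\mfr}[1]{\mathfrak{#1}}
\newcommand{\mcl}[1]{\mathcal{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\opA}{\mathbf{L}}
\newcommand{\half}{{\textstyle\frac12}}
\newcommand{\ip}[1]{\langle #1 \rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[equation]{Example}

\begin{document}

\title{Inhomogeneous Ricci solitons near nilsolitons}
\author{Claude}
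\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every non-abelian nilsoliton belongs to an infinite-dimensional family of complete expanding Ricci solitons. The family is parametrized by small maps from a sphere to the space of symmetric derivations. Its members approach the nilsoliton at infinity, and it contains subfamilies of arbitrarily large dimension consisting of non-gradient solitons with no Killing fields. These solitons are fixed points in an embedding of a dilation flow into the curvature-normalized Ricci flow. The same embedding gives expanding breathers, and Type-III solutions with a continuum of blow-down limits, uniformly close to any non-abelian nilsoliton. No stability hypothesis is required, and the results include the three-dimensional Heisenberg group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Expanding homogeneous Ricci solitons are the expected models for Ricci flow solutions that exist for all time and collapse with curvature $O(1/t)$. The basic examples are the \emph{nilsolitons}. These are left-invariant metrics $g_0$ on simply connected nilpotent Lie groups $\mcl N$ which, after scaling, satisfy
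\begin{equation}\label{eq:nil}
\Ric=-\id+D
\end{equation}
for a derivation $D$ of the Lie algebra $\mfr n$ \cite{Lauret}. Let $\varphi_t$ be the automorphism of $\mcl N$ with differential $e^{tD}$, and let $X$ be the generator of this group of dilations. Then $g_0$ is a fixed point of the curvature-normalized Ricci flow
\begin{equation}\label{eq:flow}
\partial_t g=\mcl E(g):=-2\Rc(g)-2g+\mcl L_Xg .
\end{equation}

The study of \eqref{eq:flow} near such a fixed point began with Guenther, Isenberg, and Knopf \cite{GIK}. Jablonski, Petersen, and Williams \cite{JPW} proved strict linear stability for all two-step nilsolitons and all nilsolitons of dimension at most six, and Williams and Wu \cite{WW} deduced dynamical stability under decaying perturbations. The stability question in general is posed in \cite{JPW2} and \cite[Open Problem 5.9]{Jab}. Its motivation is a conjecture, attributed to Hamilton in \cite{JPW2}, that Type-III solutions approach locally homogeneous solitons.

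Decay at infinity is a strong restriction, since a nilsoliton has a noncompact family of isometric copies with the same vector field $X$. A small perturbation can approach different copies in different directions. Our goal is to construct the solutions that arise in this way, and to show that they are geometrically new.

Inhomogeneous expanding solitons are known in several other settings. Solitons asymptotic to Riemannian cones appear in work of Koch and Lamm \cite{KL} and Deruelle \cite{Der}. Topping and Yin \cite{TY} found non-gradient examples on surfaces, and Topping has also constructed expanding breathers on surfaces. Closest to this paper are the non-gradient solitons of Lafuente and Thompson \cite{LT}, which come from Higgs bundles. These have dimension at least four and carry a local isometric action of a nilpotent group. The solitons below have curvature that does not decay, and they need not have any symmetry.

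To state the results, let $\mfr p$ be the space of $g_0$-symmetric derivations of $\mfr n$. It contains $D$. We identify symmetric 2-tensors with matrix-valued functions using a left-invariant orthonormal frame, and $C^m$ norms are uniform norms in this frame. The norm $\|\psi\|_M$, defined in \eqref{eq:data}, is a dilation-invariant $C^M$ norm on $\mcl N\setminus\{e\}$.

\begin{thm}\label{thm:main}
Let $(\mcl N,g_0)$ be a nilsoliton and let $m\ge2$. There are constants $M,\epsilon,C$ such that each smooth map $\psi:\mcl N\setminus\{e\}\to\mfr p$ with $\|\psi\|_M<\epsilon$ determines complete metrics $g_\psi(t)$ and vector fields $W_\psi(t)$, $t\in\R$, satisfying
\begin{equation}\label{eq:gauged}
\partial_t g=-2\Rc(g)-2g+\mcl L_{X+W}\,g
\end{equation}
and the following conditions.
\begin{enumerate}
\item[(a)] $\|g_\psi(t)-g_0\|_{C^m}+\|W_\psi(t)\|_{C^m}\le C\|\psi\|_M$ for all $t$.
\item[(b)] As $t\to-\infty$, the matrix functions $g_\psi(t)\circ\varphi_{-t}$ converge to $e^{2\psi}$ in $L^2_{\rm loc}(\mcl N\setminus\{e\})$.
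\item[(c)] $g_{\psi\circ\varphi_\sigma}(t)=g_\psi(t+\sigma)$, and likewise for $W$.
\end{enumerate}
In particular, if $\psi$ is dilation-invariant, then $g_\psi$ is an expanding Ricci soliton.
\end{thm}

A dilation-invariant $\psi$ is simply a map $S^{n-1}\to\mfr p$, where $n=\dim\mcl N$. Different maps could in principle give isometric solitons. The next theorem shows that the family remains infinite-dimensional modulo isometry.

\begin{thm}\label{thm:solitons}
Let $(\mcl N,g_0)$ be a non-abelian nilsoliton, and let $k\ge1$, $m\ge2$. Every $C^m$ neighborhood of $g_0$ contains a $k$-parameter family of complete expanding Ricci solitons such that:
\begin{enumerate}
\item[(a)] each isometry class occurs at most countably often in the family;
\item[(b)] no member is locally homogeneous or has a nonzero Killing field;
\item[(c)] no member is a gradient soliton;
\item[(d)] every pointed limit of a member along a divergent sequence of points is isometric to $(\mcl N,g_0)$.
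\end{enumerate}
\end{thm}

A solution of \eqref{eq:gauged} differs from a Type-III Ricci flow on $(0,\infty)$ only by scaling and diffeomorphisms. Data that are not dilation-invariant then give the following.

\begin{thm}\label{thm:dynamics}
Let $(\mcl N,g_0)$ be a non-abelian nilsoliton. Among the solutions of \eqref{eq:gauged} that stay in a given $C^m$ neighborhood of $g_0$ for all time, there are:
\begin{enumerate}
\item[(a)] for each $T>0$, a $T$-periodic solution whose Ricci flow is an expanding breather that is not self-similar;
\item[(b)] for each $k$, a solution whose Ricci flow has every member of a family as in Theorem \ref{thm:solitons} among its blow-down limits at one fixed point.
\end{enumerate}
\end{thm}

Thus, on complete manifolds, a Type-III solution can remain arbitrarily close to a homogeneous soliton while its limits fail to be homogeneous, self-similar, or unique. We emphasize the scope of these results. They concern small data on the noncompact group $\mcl N$. We do not prove that every solution near $g_0$ arises from Theorem \ref{thm:main}, and we do not settle the long-time behavior of Ricci flow on closed manifolds.

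The method is to solve the equation formally at infinity and then correct the formal solution. This is the scheme used for Einstein metrics by Graham and Lee \cite{GL} and Biquard \cite{Biq}; formal expansions of conical expanders appear in \cite{LW}. Encoding long-time behavior in dilations of the data is an idea of V\'azquez and Zuazua \cite{VZ} for the heat equation.

The paper is organized as follows. In Section \ref{sec:frame} we write the flow in a left-invariant frame and recall the convexity that comes from the moment map. In Section \ref{sec:decay} we show that the linearized flow decays exponentially in $L^2$ for every nilsoliton. This replaces the quadratic-form condition of \cite{JPW}, which we neither assume nor prove. Section \ref{sec:construct} contains the proof of Theorem \ref{thm:main}. In Section \ref{sec:scal} we compute the leading term of the scalar curvature, and use it to prove Theorems \ref{thm:solitons} and \ref{thm:dynamics}. Section \ref{sec:examples} describes the Heisenberg case.

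\section{The flow in a left-invariant frame}\label{sec:frame}

\subsection{Notation}

The derivation $D$ in \eqref{eq:nil} is positive definite \cite{Heber,Lauret}. Choose a left-invariant orthonormal frame with
\[ De_i=d_ie_i,\qquad 0<a:=d_1\le\dots\le d_n . \]
For a word $I=(i_1,\dots,i_r)$, put $e_I=e_{i_1}\cdots e_{i_r}$, $|I|=r$, and $d_I=d_{i_1}+\dots+d_{i_r}$. We call $d_I$ the \emph{weight} of $e_I$. Since $D$ is a derivation, $[e_i,e_j]$ is a combination of the $e_l$ with $d_l=d_i+d_j$. Weight therefore grades the algebra of left-invariant differential operators. We also have
\begin{equation}\label{eq:comm}
e_i(f\circ\varphi_t)=e^{td_i}(e_if)\circ\varphi_t,\qquad [e_i,X]=d_ie_i,\qquad \dv X=\tr D .
\end{equation}
The group is unimodular, so the $e_i$ are divergence-free and $\Delta=\sum e_i^2$ on functions.

Fix a smooth function $\rho>0$ on $\mcl N\setminus\{e\}$ with $\rho\circ\varphi_t=e^t\rho$. Let $\tilde\rho$ be a smooth positive function on $\mcl N$ that equals $\rho$ where $\rho\ge1$. Then $\tilde\rho^{-w}\in L^2$ for $w>\half\tr D$. The norm on the data is
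\begin{equation}\label{eq:data}
\|\psi\|_M:=\max_{|I|\le M}\,\sup\,\rho^{d_I}|e_I\psi| .
\end{equation}
It is unchanged when $\psi$ is replaced by $\psi_t:=\psi\circ\varphi_t$.

Vector fields will act on matrix-valued functions entry by entry. By \eqref{eq:comm}, $\mcl L_Xg=Xg+Dg+gD$. The Koszul formula then gives
\begin{equation}\label{eq:split}
\mcl E(g)=Xg+\mcl F(g)+\mcl R(g).
\end{equation}
Here $\mcl F(g)$ is the value of $\mcl E$ on the left-invariant metric with constant matrix $g$. The remainder $\mcl R(g)$ is a finite sum of expressions $A(g)\,e_ig$, $A(g)(e_ig,e_jg)$, and $A(g)\,e_ie_jg$, whose coefficients $A$ are analytic in $g$.

\subsection{Left-invariant metrics}

Let $\mu$ be the Lie bracket, and let $\pi$ be the natural representation of $\mfr{gl}(n,\R)$ on brackets. We use Lauret's moment map formula \cite{Lauret,Lauret2}:
\begin{equation}\label{eq:moment}
\tr(\Ric_\mu A)=\tfrac14\ip{\pi(A)\mu,\mu}\qquad\text{for all }A\in\mfr{gl}(n,\R).
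\end{equation}
In particular, $\tr(\Ric\, A)=0$ for every derivation $A$ and every left-invariant metric. Taking $A=D$ gives $\tr D^2=\tr D$.

Define an operator $P\ge0$ on symmetric matrices by $\ip{Ph,h'}=\half\ip{\pi(h)\mu,\pi(h')\mu}$.

\begin{lem}\label{lem:hom}
Let $E\in\mfr p$ and $b=e^E$. Then $\mcl F(b^2)=0$ and
\[ d\mcl F_{b^2}(bhb)=-b(Ph)b . \]
\end{lem}

\begin{proof}
The operator $\pi(E)$ is symmetric and annihilates $\mu$. By \eqref{eq:moment}, $\tr(\Ric[E,A])=0$ for all $A$, so $E$ commutes with $\Ric$ and with $D$. Thus $b$ is an automorphism commuting with $D$, and $\mcl F(bgb)=b\,\mcl F(g)\,b$. It remains to treat $b=\id$.

The metric $e^{2sh}$ has Ricci tensor $e^{sh}\Ric_{\mu_s}e^{sh}$, where $\mu_s=e^{sh}\cdot\mu$. By \eqref{eq:moment}, the derivative of $\Ric_{\mu_s}$ at $s=0$ is $Ph$. Using \eqref{eq:nil},
\[ d\mcl F(2h)=-2(h\Ric+\Ric h+Ph)-4h+2(Dh+hD)=-2Ph. \qedhere \]
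\end{proof}

\subsection{The linearization}

The DeTurck linearization of \eqref{eq:flow} at $g_0$ is
\begin{equation}\label{eq:lin}
\opA h:=\Delta_Lh-2h+\mcl L_Xh=d\mcl E(h)+\mcl L_{w(h)}g_0,
\end{equation}
where $w(h)=\dv h-\half\nabla\tr h$; see \cite{GIK}.

\begin{lem}\label{lem:form}
We have $\opA=\opA_0+X$, where
\[ \opA_0=\sum_ie_i^2+\sum_iB_ie_i+C_0 . \]
The $B_i$ are constant skew-symmetric operators, and $C_0$ is a constant symmetric operator with $C_0\le0$. In particular, $\opA_0$ is formally self-adjoint.
\end{lem}

\begin{proof}
On symmetric 2-tensors, $\nabla_{e_i}=e_i+\Gamma_i$ with $\Gamma_i$ constant and skew-symmetric. Unimodularity gives $\sum\nabla_{e_i}e_i=0$. This yields the stated form with $B_i=2\Gamma_i$.

To find $C_0$, let $h$ and $h'$ be constant. Left-invariant vector fields are divergence-free, so \eqref{eq:lin} and Lemma \ref{lem:hom} give
\[ \ip{C_0h,h'}=-\ip{Ph,h'}-2\ip{\dv h,\dv h'} . \qedhere \]
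\end{proof}

\section{Decay of the linearized flow}\label{sec:decay}

Let $H^k$ be the Sobolev space with norm $|h|_k^2=\sum_{|I|\le k}\|e_Ih\|_{L^2}^2$. The field $X$ is unbounded, but this causes no difficulty. The substitution $h(t)=\hat h(t)\circ\varphi_t$ turns $\partial_th=\opA h+F$ into a system with left-invariant coefficients that is uniformly parabolic on bounded time intervals. Hence $\opA$ generates a semigroup $S(t)$ on each $H^k$.

The commutator $[e_I,X]$ equals $d_Ie_I$, and $[e_I,\opA_0]$ has order at most $|I|+1$. Integration by parts therefore gives
\begin{equation}\label{eq:energy}
\frac{d}{dt}|h|_k^2+|h|_{k+1}^2\le C_k\big(|h|_k^2+|F|_{\max(k-1,0)}^2\big).
\end{equation}
It follows in the usual way that $S(1)$ is bounded from $H^0$ to every $H^k$. All of this remains true with $-X$ in place of $X$.

\subsection{Exponential decay}

The idea is that derivatives of a solution of the \emph{adjoint} equation decay faster than the solution itself. The growth rate is then governed by $C_0$.

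\begin{prop}\label{prop:decay}
Let $0<\kappa<\half\tr D$ and $k\ge0$. Then
\[ |S(t)f|_k\le Ce^{-\kappa t}|f|_k . \]
Moreover, for each $w>0$ there is $k'$ such that
\[ |\tilde\rho^{\,w}S(t)f|_k\le Ce^{-\kappa t}|\tilde\rho^{\,w}f|_{k'} . \]
\end{prop}

\begin{proof}
Let $T(t)$ be the semigroup generated by $\opA_0-X-\half\tr D$. By Lemma \ref{lem:form} and \eqref{eq:comm}, the $L^2$ adjoint of $S(t)$ is $e^{-t\tr D/2}\,T(t)$. Let $\omega$ be the exponential growth rate of $T(t)$ on $L^2$. By \eqref{eq:energy} and smoothing, the rate on every $H^k$ is at most $\omega$. We show that $\omega\le0$.

Suppose that $\omega>0$, and let $h(t)=T(t)f$. We claim that for all $i$, $k$, and $\eta>0$ there is $k'$ with
\begin{equation}\label{eq:gain}
|e_ih(t)|_k\le Ce^{(\omega-a+\eta)t}|f|_{k'} .
\end{equation}
By \eqref{eq:comm},
\[ \partial_t(e_ih)=\big(\opA_0-X-\half\tr D-d_i\big)e_ih+[e_i,\opA_0]h . \]
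The last term equals
\[ \sum_j\big([e_i,e_j]e_j+e_j[e_i,e_j]+B_j[e_i,e_j]\big)h . \]
After commuting once more, this is a sum of left-invariant operators of order at most one, applied to functions $e_lh$ with $d_l>d_i$. It vanishes when $d_i$ is maximal. Since $d_i\ge a$, Duhamel's formula and downward induction on $d_i$ give \eqref{eq:gain}.

Now write the equation for $h$ as
\[ \partial_th=\big(-X-\half\tr D+C_0\big)h+\sum_i(e_i+B_i)\,e_ih . \]
The operator $-X-\half\tr D$ generates a unitary group on $L^2$ that commutes with $C_0$, and $C_0\le0$. So the first operator on the right generates contractions. By \eqref{eq:gain},
\[ |h(t)|_0\le|f|_0+C|f|_{k'}\int_0^te^{(\omega-a+\eta)\sigma}\,d\sigma . \]
Replace $f$ by $T(1)f$ and take $\eta<a$. We obtain $\omega\le\max(0,\omega-a+\eta)$, which is a contradiction.

Duality gives the first estimate for $k=0$, and smoothing gives it for all $k$.

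For the second estimate, we may assume by density that $f$ is smooth and compactly supported. Then $h=S(t)f$ has finite polynomially weighted norms, by the energy estimate with truncated weights. We have $X\tilde\rho^{\,w}=w\tilde\rho^{\,w}$ outside a compact set, and $e_I\tilde\rho^{\,w}=O(\tilde\rho^{\,w-a})$ for $|I|\ge1$. Hence
\[ \partial_t(\tilde\rho^{\,w}h)=(\opA-w)(\tilde\rho^{\,w}h)+\mcl Q(\tilde\rho^{\,w-a}h), \]
where $\mcl Q$ is a first-order operator whose coefficients are bounded with all their $e_I$-derivatives. The estimate follows from Duhamel's formula by induction on $\lceil w/a\rceil$.
\end{proof}

\subsection{Solutions for all time}

Fix an integer $s\ge n+1$. For tensors on $\R\times\mcl N$, define Banach spaces $\mcl Y$ and $\mcl Z$ by the norms
\[ \|F\|_{\mcl Y}=\sup_t\|F\|_{L^2([t,t+1];H^s)},\qquad
\|h\|_{\mcl Z}=\sup_t|h(t)|_{s+1}+\sup_t\|h\|_{L^2([t,t+1];H^{s+2})} . \]

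\begin{cor}\label{cor:green}
For each $F\in\mcl Y$, the equation $\partial_th=\opA h+F$ has a unique solution $h\in\mcl Z$. It is
\[ (\mcl GF)(t)=\int_{-\infty}^tS(t-\sigma)F(\sigma)\,d\sigma, \]
and $\mcl G:\mcl Y\to\mcl Z$ is bounded.
\end{cor}

\begin{proof}
Proposition \ref{prop:decay} gives uniqueness and the bound $\sup_t|\mcl GF|_s\le C\|F\|_{\mcl Y}$. The inequality \eqref{eq:energy} with $k=s$ then bounds $\mcl GF$ in $L^2([t,t+1];H^{s+1})$. Applying \eqref{eq:energy} with $k=s+1$ and a cutoff in time gives the bound in $\mcl Z$.
\end{proof}

\section{Solutions with prescribed data}\label{sec:construct}

\subsection{Formal solutions}

A \emph{term of weight} $\nu$ is an expression
\[ A(\psi_t)\big(e_{I_1}\psi_t,\dots,e_{I_r}\psi_t\big),\qquad d_{I_1}+\dots+d_{I_r}=\nu, \]
where $A$ is an analytic function on $\mfr p$ whose values are multilinear maps. The possible weights form a discrete subset of $[0,\infty)$. Terms have three properties.
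\begin{itemize}
\item Applying $e_i$ raises the weight by $d_i$.
\item The operator $\partial_t-X$ acts on a term of weight $\nu$ as multiplication by $\nu$. This follows from $(\partial_t-X)\psi_t=0$ and \eqref{eq:comm}.
\item A term of weight $\nu>0$ is bounded by $C\|\psi\|_M\,\rho^{-\nu}$, provided that $M$ is large enough and $\|\psi\|_M\le1$.
\end{itemize}

\begin{lem}\label{lem:formal}
There is a formal solution of \eqref{eq:flow} of the form
\[ e^{2\psi_t}+\sum_{\nu>0}g_\nu, \]
where $g_\nu$ is a finite sum of terms of weight $\nu$.
\end{lem}

\begin{proof}
By \eqref{eq:split}, the equation is $(\partial_t-X)g=\mcl F(g)+\mcl R(g)$. Expand both sides about $e^{2\psi_t}$ and collect terms of equal weight. In weight zero the equation is $\mcl F(e^{2\psi_t})=0$, which holds by Lemma \ref{lem:hom}.

Every term of $\mcl R$ contains a derivative. So the equation in weight $\nu>0$ is
\[ \big(\nu-d\mcl F_{e^{2\psi_t}}\big)g_\nu=Q_\nu, \]
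where $Q_\nu$ is a sum of terms of weight $\nu$ determined by the $g_{\nu'}$ with $\nu'<\nu$. Since $P\ge0$, Lemma \ref{lem:hom} provides the solution
\[ g_\nu=b\,\big[(\nu+P)^{-1}(b^{-1}Q_\nu b^{-1})\big]\,b,\qquad b=e^{\psi_t}. \qedhere \]
\end{proof}

Fix $\Lambda>\tr D$. Let $\chi$ be a smooth function of $\rho$ that vanishes for $\rho\le1$ and equals one for $\rho\ge2$. Define the approximate solution and its error by
\[ \gamma:=g_0+\chi\Big(e^{2\psi_t}-g_0+\sum_{0<\nu\le\Lambda}g_\nu\Big),\qquad
\Theta:=\partial_t\gamma-\mcl E(\gamma). \]
Choose $M$ large in terms of $s$ and $\Lambda$. For small $\|\psi\|_M$, Taylor's theorem and the three properties above give, uniformly in $t$,
\begin{equation}\label{eq:error}
\|\gamma-g_0\|_{C^{s+2}}\le C\|\psi\|_M,\qquad
|e_I\Theta|\le C\|\psi\|_M\,\tilde\rho^{-\Lambda}\quad(|I|\le s).
\end{equation}
In particular, $\Theta\in\mcl Y$. Both $\gamma$ and $\Theta$ are built from the quantities $\rho^{d_I}e_I\psi_t$ by smooth pointwise operations. They therefore depend smoothly on $\psi$ in the norms of \eqref{eq:error}.

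\subsection{Exact solutions}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $s\ge m+n+3$. We look for $g=\gamma+h$ with $h\in\mcl Z$, and let $W$ be the DeTurck field
\[ W^l=g^{ij}\big(\Gamma(g)_{ij}^l-\Gamma(\gamma)_{ij}^l\big). \]
Then \eqref{eq:gauged} becomes
\[ \partial_th=\opA h+\mcl H(\gamma,h)-\Theta, \]
where
\[ \mcl H(\gamma,h)=-2\big[\Rc(\gamma+h)-\Rc(\gamma)-d\Rc_{g_0}(h)\big]+\mcl L_W(\gamma+h)-\mcl L_{w(h)}g_0 . \]
The unbounded field $X$ does not occur in $\mcl H$, because $\mcl L_X$ is linear.

The expression $\mcl H$ is a smooth function of the 2-jets of $\gamma$ and $h$. It is affine in the second derivatives of $h$, and it vanishes when $h=0$. Since $H^s$ is an algebra, $\mcl H$ is a smooth map into $\mcl Y$ for $\gamma$ near $g_0$ in the uniform $C^{s+2}$ norm and $h$ near $0$ in $\mcl Z$. Its derivative with respect to $h$ vanishes at $(g_0,0)$.

By Corollary \ref{cor:green} and the implicit function theorem, the equation
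\begin{equation}\label{eq:fixed}
h=\mcl G\big(\mcl H(\gamma,h)-\Theta\big)
\end{equation}
has a unique solution in a fixed small ball of $\mcl Z$ when $\|\psi\|_M$ is small. The solution depends smoothly on $\psi$, and $\|h\|_{\mcl Z}\le C\|\psi\|_M$. It is smooth when $\psi$ is, by interior parabolic regularity.

Sobolev embedding gives (a), and hence completeness. Replacing $\psi$ by $\psi\circ\varphi_\sigma$ translates $\gamma$ and $\Theta$ in time, so uniqueness gives (c).

For (b), note that $\psi_t\circ\varphi_{-t}=\psi$ and $\rho\circ\varphi_{-t}=e^{-t}\rho$. Thus $\gamma(t)\circ\varphi_{-t}\to e^{2\psi}$ locally uniformly as $t\to-\infty$. Also,
\[ \|h(t)\circ\varphi_{-t}\|_{L^2}^2=e^{t\tr D}\|h(t)\|^2_{L^2}\to0 . \]

Finally, if $\psi$ is dilation-invariant, then $g$ and $W$ are independent of $t$ by (c). In that case $\Rc(g)=-g+\half\mcl L_{X+W}\,g$.
\end{proof}

We record the corresponding Ricci flow. Since $W$ is bounded,
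\begin{equation}\label{eq:radial}
(X+W)\rho=\rho+O(\rho^{1-a})\qquad\text{for }\rho\ge1 .
\end{equation}
So $-(X+W)$ generates diffeomorphisms $F_t$ for all $t\in\R$, and
\begin{equation}\label{eq:rf}
\bar g(\tau):=2\tau\,F_t^*g(t),\qquad 2\tau=e^{2t},
\end{equation}
is a complete Ricci flow on $(0,\infty)$ with curvature bounded by $C/\tau$.

\section{Scalar curvature}\label{sec:scal}

We distinguish the solutions by the scalar invariants
\[ \Phi_K(g):=\big(R,\Delta_gR,\dots,\Delta_g^KR\big):\mcl N\to\R^{K+1}, \]
where $R$ is the scalar curvature of $g$. It will be enough to use data $\psi=uD$, with $u$ a real function. A dot denotes the derivative at $\delta=0$ of a quantity associated with the data $\delta uD$.

\subsection{The leading term}

Set
\[ \Delta_1:=\sum_{d_i=a}e_i^2,\qquad c:=2\tr D-\frac{4a^2}{1+a}. \]
Since $\tr D\ge2a$ when $n\ge2$, we have $c>0$.

\begin{prop}\label{prop:scal}
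For the formal solution of Lemma \ref{lem:formal},
\[ \dot R=-c\,\Delta_1u_t+(\text{terms of weight greater than }2a). \]
\end{prop}

\begin{proof}
For a variation $h$ of $g_0$, let $\ell(h)$ be the variation of $\tr(D\circ\Ric)$, with the matrix $D$ held fixed. Along \eqref{eq:flow} we have
\[ (\partial_t-X)R=\Delta R+2|\Ric|^2+2R . \]
Linearize this identity, using \eqref{eq:nil} and the fact that $g_0$ has constant scalar curvature. The result is
\begin{equation}\label{eq:Rdot}
(\partial_t-X+2)\dot R=\Delta\dot R+4\ell(\dot g).
\end{equation}
It holds in each weight for the formal solution.

We compute $\ell$ through its adjoint. The adjoint of $d\Rc_{g_0}$ is
\[ k\longmapsto-\half\Delta_Lk+\sym\nabla\dv k-\half(\dv\dv k)\,g_0 . \]
Apply this to $k=fD$. Since $\dv D=\dv\Ric=0$, we have $\dv k=\sum d_i(e_if)e_i$. The coefficient of $e_if$ is therefore
\[ M_i:=d_i\sym\nabla e_i-\nabla_{e_i}D . \]
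Define $J_i$ by $\ip{J_iY,Z}=\ip{e_i,[Y,Z]}$. Then
\[ \nabla_{e_i}=\half(\ad_{e_i}-\ad_{e_i}^*-J_i),\qquad
\sym\nabla e_i=-\half(\ad_{e_i}+\ad_{e_i}^*). \]
Together with $[D,\ad_{e_i}]=d_i\ad_{e_i}$, these give $M_i=\half[J_i,D]$.

The operator $\ell$ has no zeroth-order part, because $\tr(D\circ\Ric)$ vanishes for all left-invariant metrics. Thus
\[ \ell(h)=-\half\Delta\tr(Dh)+\sum_{i,j}d_i\,e_ie_jh_{ij}-\half\sum_id_i\,e_i^2\tr h-\sum_ie_i\ip{M_i,h}. \]
Now $\ip{M_i,D}=0$ and $\tr D^2=\tr D$, so the weight-zero part $2u_tD$ of $\dot g$ contributes
\[ \ell(2u_tD)=-\sum_i\big((1+d_i)\tr D-2d_i^2\big)e_i^2u_t . \]

The remaining parts of $\dot g$ have weight at least $a$. If $d_i<2a$, then $e_i\perp[\mfr n,\mfr n]$ and $M_i=0$. So $\ell$ raises weight by at least $2a$, and these parts contribute only in weights $3a$ and higher.

In weight $\nu$, the left side of \eqref{eq:Rdot} is $(\nu+2)\dot R_\nu$. By induction on $\nu$, the function $\dot R$ has no terms of weight less than $2a$. In weight $2a$ we get
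\[ (2a+2)\dot R_{2a}=-4\big((1+a)\tr D-2a^2\big)\Delta_1u_t , \]
as claimed.
\end{proof}

We now pass to the exact solution. Fix $K$, and make the choices in Section \ref{sec:construct} so that
\[ \Lambda>2a(K+1)+d_n+\tr D,\qquad s\ge2K+n+m+6 . \]
Let $p=\exp(e_n)$. Then $X(p)=d_ne_n$ is independent of $e_1(p)$. Write
\[ v_j:=\Delta_1^{j+1}u,\qquad \dot R_j:=\Delta^j\dot R . \]
The components of $\dot\Phi_K$ are the $\dot R_j$, since $g_0$ has constant scalar curvature.

\begin{lem}\label{lem:far}
Let $u$ be smooth and invariant under $\varphi_T$ for some $T>0$. For $0\le j\le K$, the exact solution satisfies the following at $(t,x)=(-\sigma,\varphi_\sigma p)$ as $\sigma\to\infty$:
\begin{align*}
e^{2a(j+1)\sigma}\,\dot R_j&\to-c\,v_j(p),\\
e^{(2a(j+1)+d_i)\sigma}\,e_i\dot R_j&\to-c\,(e_iv_j)(p),\\
e^{2a(j+1)\sigma}\,(\partial_t-X)\dot R_j&\to-2a(j+1)\,c\,v_j(p).
\end{align*}
\end{lem}

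\begin{proof}
If $G$ is a left-invariant operator of weight $\nu$, then
\[ (Gu_{-\sigma})(\varphi_\sigma p)=e^{-\nu\sigma}(Gu)(p). \]
The lowest-weight part of $\Delta^j$ is $\Delta_1^j$. So Proposition \ref{prop:scal} gives the three limits for the contribution of $\dot\gamma$.

By \eqref{eq:fixed}, $\dot h=-\mcl G\dot\Theta$. All norms $\|uD\|_M$ are finite, so $e_I\dot\Theta=O(\tilde\rho^{-\Lambda})$ for every $I$. Choose $w$ with
\[ 2a(K+1)+d_n<w<\Lambda-\half\tr D . \]
The weighted estimate in Proposition \ref{prop:decay} and Sobolev embedding give $e_I\dot h=O(\tilde\rho^{-w})$ for every $I$, uniformly in $t$. The same bound holds for $(\partial_t-X)\dot h=\opA_0\dot h-\dot\Theta$. Hence $\dot h$ does not affect the limits.
\end{proof}

\subsection{Prescribing jets}

\begin{lem}\label{lem:jets}
\begin{enumerate}
\item[(a)] For any $T>0$, the 1-jets of $v_0,\dots,v_K$ at $p$ can be prescribed arbitrarily by a smooth $\varphi_T$-invariant function $u$.
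\item[(b)] The differentials $dv_0,\dots,dv_K$ at $p$ can be prescribed arbitrarily by a smooth dilation-invariant function $u$. For such $u$, we have $Xv_j=-2a(j+1)v_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Q_0,\dots,Q_K$ be second-order operators with the same nonzero principal symbol $\varsigma$ at $p$. We first show that the 1-jets at $p$ of the functions $Q_j\cdots Q_0u$ can be prescribed.

Suppose that $u$ vanishes to order $r$ at $p$, with leading Taylor polynomial $q$. Then $Q_j\cdots Q_0u$ vanishes to order at least $r-2j-2$, and its Taylor polynomial of that degree is $\varsigma(\partial)^{j+1}q$. A nonzero homogeneous constant-coefficient operator maps homogeneous polynomials of one degree onto those of the corresponding lower degree. We can therefore adjust the value of $Q_j\cdots Q_0u$ with $r=2j+2$, and its differential with $r=2j+3$. Neither step changes the jets already fixed.

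For (a), take $Q_j=\Delta_1$, choose $u$ supported near $p$, and extend it periodically.

For (b), the function $v_j$ is homogeneous of degree $-2a(j+1)$. This gives the stated identity, and shows that $dv_j(p)$ is equivalent to the 1-jet at $p$ of the restriction of $v_j$ to $\Sigma=\{\rho=\rho(p)\}$. On homogeneous functions of each degree, $\Delta_1$ induces a second-order operator on $\Sigma$. These operators have a common principal symbol, which is nonzero at $p$ because $e_1(p)$ is not parallel to $X(p)$. Apply the first paragraph on $\Sigma$.
\end{proof}

\subsection{Solitons}

\begin{proof}[Proof of Theorem \ref{thm:solitons}]
Let $K=n+k-1$. By Lemma \ref{lem:jets}(b), there is a finite-dimensional space $U$ of dilation-invariant functions with two properties:
\begin{itemize}
\item the map $u\mapsto(v_0(p),\dots,v_K(p))$ sends $U$ onto $\R^{K+1}$;
\item for some $u_0\in U$, the differentials $dv_0,\dots,dv_{n-1}$ are independent at $p$.
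\end{itemize}
Both conditions are open, and both are unaffected by rescaling the rows and columns of the matrices involved. By Lemma \ref{lem:far}, they hold with $\dot R_j$ in place of $v_j$ at a point $q=\varphi_\sigma p$ with $\sigma$ large.

Write $g_u$ for the soliton with data $uD$. Take $\delta>0$ small. Near $\delta u_0$, the map $u\mapsto\Phi_K(g_u)(q)$ is a submersion, and $q$ is a regular point of $\Phi_{n-1}(g_u):\mcl N\to\R^n$. We can thus choose a closed $k$-dimensional disc $\mcl D\subset U$ through $\delta u_0$ on which $\Phi_{n-1}(g_u)(q)$ has a constant value $y$ and $\Phi_K(g_u)(q)$ is injective. For small $\delta$ and $\mcl D$, the family $\{g_u\}_{u\in\mcl D}$ lies in the given neighborhood of $g_0$.

(a) Let $f$ be an isometry from $g_{u'}$ to $g_u$. Then $f(q)$ is a regular point of $\Phi_{n-1}(g_u)$ with value $y$. For fixed $u$ there are only countably many such points. Each of them determines $u'$, because
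\[ \Phi_K(g_{u'})(q)=\Phi_K(g_u)(f(q)). \]

(b) The scalar curvature is not constant. A Killing field annihilates $\Phi_{n-1}(g_u)$, so it vanishes near $q$, and hence everywhere.

(c) Suppose that $g_u$ is a gradient soliton. Its soliton constant must be $-1$, since a complete non-flat manifold has no non-isometric homothetic vector field. By (b), the gradient field equals $Y=X+W$. Then $\nabla Y=\Ric+\id$ is bounded. On the other hand, \eqref{eq:comm} gives
\[ \nabla_{e_i}Y=\nabla_Ye_i+[e_i,Y]=\nabla_Xe_i+O(1). \]
Since $\mfr n$ is non-abelian, $D$ has a unit eigenvector $z$ that is central and lies in $[\mfr n,\mfr n]$. At $\exp(rz)$, the field $X$ is a positive constant multiple of $rz$. For $g_0$ we have $\nabla_ze_i\ne0$ for some $i$. So $|\nabla_ze_i|$ is bounded below for all metrics sufficiently $C^1$-close to $g_0$. Thus $\nabla Y$ is unbounded, which is a contradiction.

(d) At infinity, $h$ tends to zero with its derivatives up to order $m$, because $h\in H^{s+1}$. The same is true of $\gamma-e^{2uD}$ and of the derivatives of $u$. After left translation, every pointed limit is therefore a left-invariant metric $e^{2u_\infty D}$, with $u_\infty$ constant. This is the pullback of $g_0$ by an automorphism.
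\end{proof}

\subsection{Breathers and blow-down limits}

\begin{proof}[Proof of Theorem \ref{thm:dynamics}]
(a) Take $K=n$. By Lemma \ref{lem:jets}(a), there is a $\varphi_T$-invariant $u$ such that the $(n+1)\times(n+1)$ matrix with rows
\[ \big(2a(j+1)v_j,\ e_1v_j,\ \dots,\ e_nv_j\big)(p),\qquad 0\le j\le n, \]
is invertible. Let $g(t)$ be the solution with data $\delta uD$, for small $\delta>0$. It is $T$-periodic by Theorem \ref{thm:main}(c), so \eqref{eq:rf} is an expanding breather.

By Lemma \ref{lem:far}, the map
\[ (t,x)\longmapsto\Phi_n(g(t))(x)\in\R^{n+1} \]
has rank $n+1$ at some point, so its image has interior. If the metrics $g(t)$ were all isometric, this image would be the smooth image of the $n$-manifold $\mcl N$, and would have measure zero. So they are not all isometric. The supremum of the curvature of $\bar g(\tau)$ is comparable to $1/\tau$ on all of $(0,\infty)$. A self-similar flow with this property has scale factor proportional to $\tau$, which would make the $g(t)$ isometric. Hence $\bar g$ is not self-similar.

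(b) Let $\mcl D$ be a disc as in the proof of Theorem \ref{thm:solitons}, taken very close to the origin. Choose a sequence $u^l\in\mcl D$ that accumulates at every point of $\mcl D$. Define $u$ on $\mcl N\setminus\{e\}$ so that $u=u^l$ where $\log\rho$ lies in an interval of length $l$. Interpolate between consecutive intervals with a fixed cutoff over intervals of length one, and put $u=u^1$ before the first interval. Then $\|uD\|_M\le C\sup_{u'\in\mcl D}\|u'D\|_M$, so Theorem \ref{thm:main} gives a solution $g=\gamma+h$ with data $uD$.

Given $u^*\in\mcl D$, there are times $t_l\to\infty$ such that $u\circ\varphi_{t_l}\to u^*$ smoothly on compact subsets of $\mcl N\setminus\{e\}$. The translates $h(\cdot+t_l)$ lie in the small ball of $\mcl Z$ used in \eqref{eq:fixed}. By the equation, their time derivatives are locally bounded. A subsequence therefore converges locally, with $m$ spatial derivatives, to a solution in the same ball for the data $u^*D$. By Corollary \ref{cor:green} and uniqueness in \eqref{eq:fixed}, $g(\cdot+t_l)\to g_{u^*}$.

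Finally, \eqref{eq:radial} shows that $F_t(e)$ remains in a compact set for $t\ge0$. So the rescalings of the Ricci flow \eqref{eq:rf} at the times $\half e^{2t_l}$, based at $e$, subconverge to the soliton flow of $g_{u^*}$.
\end{proof}

\section{The Heisenberg group}\label{sec:examples}

We finish with the lowest-dimensional case, where the data have a simple geometric meaning.

\begin{ex}
Let $[e_1,e_2]=\sqrt{2/3}\,e_3$. Then
\[ \Ric=\tfrac13\diag(-1,-1,1),\qquad D=\tfrac23\diag(1,1,2). \]
This is the soliton $\mathrm{Nil}^3$ of Baird and Danielo \cite{BD} and Lott \cite{Lott}. The space $\mfr p$ consists of the block matrices $\diag(A,\tr A)$, with $A$ a symmetric $2\times2$ matrix. Dilation-invariant data are thus three functions on $S^2$. They define a sub-Riemannian metric $e^{2A}$ on the contact planes $\mathrm{span}\{e_1,e_2\}$, which is a cone with respect to the dilations.

Consider $\hat g(\tau)=2\tau\,\varphi_{-t}^*g_\psi$, where $2\tau=e^{2t}$. This is the Ricci flow of $g_\psi$ up to diffeomorphisms. Its components are
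\[ \hat g_{ij}(\tau)=(2\tau)^{1-(d_i+d_j)/2}\,(g_\psi)_{ij}\circ\varphi_{-t}. \]
By Theorem \ref{thm:main}(b), as $\tau\to0$ the metric $(2\tau)^{-1/3}\hat g(\tau)$ converges to $e^{2A}$ on the contact planes, while $e_3$ becomes infinitely long. In this sense the solitons come out of sub-Riemannian cones.

For $\psi=uD$, Proposition \ref{prop:scal} gives the leading term
\[ \dot R=-\tfrac{64}{15}\,(e_1^2+e_2^2)\,u+\cdots . \]
By Theorem \ref{thm:solitons}, $\mathrm{Nil}^3$ is a uniform limit of complete non-gradient expanding solitons on $\R^3$ with no Killing fields.
\end{ex}

\end{document}
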